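# HAAG DUALITY AND THE STRESS-ENERGY TENSOR IN CONFORMAL QUANTUM FIELD THEORY

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** A conformal net in space-time dimension $d\ge3$ with a self-adjoint stress-energy tensor satisfies Haag duality on Minkowski space itself, and not only on the universal covering of its compactification. Duality holds for double cones and for diamonds with star-shaped base, and the time-slice property follows. For chiral theories, where duality on the line may fail, we show that it can fail in only one way. The dual net of a diffeomorphism covariant net is again diffeomorphism covariant. If it is larger than the original net, it has the $U(1)$-current net as a tensor factor, and the two stress-energy tensors differ by a derivative of the current. In particular, a conformal net on the circle with countably many sectors is strongly additive.

## Introduction

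A net of von Neumann algebras $\mathcal O\to\mathcal R(\mathcal O)$ on Minkowski space $M$ satisfies Haag duality if every operator commuting with the observables spacelike to a region is an observable of that region:
$$\mathcal R(\mathcal O')'=\mathcal R(\mathcal O).$$
The theory of superselection sectors starts from this property [18]. Its validity for regions of simple shape is also the standing assumption in the algebraic analysis of generalized symmetries [9].

Duality has been checked for free fields [1] and in various two-dimensional models, but the general theorems give less. Bisognano and Wichmann [2] proved it for wedges. This shows that the dual net $\mathcal R^d(\mathcal O)=\mathcal R(\mathcal O')'$ is local, but not that it coincides with $\mathcal R$. Brunetti, Guido and Longo [4] proved that every conformal net satisfies duality for double cones on the superworld $\tilde M$, the universal covering of compactified Minkowski space. There the complement of a double cone contains a neighbourhood of spatial infinity, and they point out that duality on $M$ may fail. It does fail for generalized free fields [11, 23]. In two dimensions it fails even for the Virasoro nets with $c>1$, as Buchholz and Schulz-Mirbach discovered [7].

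This paper addresses the question for theories with a stress-energy tensor. For $d\ge3$ we prove that duality on $M$ always holds (Theorem 2.4). It holds also for diamonds with star-shaped base, where the algebra of the diamond is the one generated by the double cones inside it (Theorem 2.5). No split property and no assumption on superselection sectors are needed. We know of no earlier model-independent proof of Haag duality for bounded regions of $M$ in these dimensions.

The proof has two parts. We first show that duality can fail only if a conformal generator is spontaneously broken in the dual net. This parallels Roberts' relation between duality and broken gauge symmetries [26]. The mass gap argument behind Goldstone's theorem [19, 5] then shows that such a breaking requires the stress-energy tensor to create massless particles from the vacuum. That is possible only for $d\le2$.

In the chiral case the Goldstone particle can be identified. Guido, Longo and Wiesbrock [17] showed that the dual net of a Möbius covariant net is Möbius covariant, with respect to a new representation; see also [28]. We prove that diffeomorphism covariance is inherited as well, and that the two stress-energy tensors are related by
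$$T(f)=T^d(f)+q\,j(f'),\qquad c=c^d+12q^2 ,$$
where $j$ is a $U(1)$ current of the dual net (Theorem 3.5). Duality on the line, that is strong additivity, holds exactly when $q=0$. Buchholz and Schulz-Mirbach [7] used a modification of this form for the free current. The theorem says that every failure of strong additivity is of this kind.

Strong additivity was known for the Virasoro nets with $c\le1$ [20, 29] and for nets with finite $\mu$-index [22]. Corollary 3.6 gives it for all nets with $c\le1$ and for all nets with countably many sectors.

Two limitations should be stated. For $d\ge3$ the existence and essential self-adjointness of the stress-energy tensor are hypotheses; for chiral nets they follow from diffeomorphism covariance. For non-chiral two-dimensional nets we obtain a criterion and a sufficient condition for duality, but no structure theorem.

## 1. Conformal nets with a stress-energy tensor, general setting

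In this section $d\ge2$. We recall what is needed from [4] and state our assumptions on the stress-energy tensor.

*The superworld.* Let $\tilde M=\mathbb R\times S^{d-1}$, with time coordinate $t$. Minkowski space $M$ is identified with the set of points spacelike to a point $\iota$ of the sphere $t=0$, called spatial infinity. The hyperplane $x_0=0$ is this sphere with $\iota$ removed.

Let $\mathcal K$ be the family of double cones of $M$, and $\tilde{\mathcal K}$ the family of their images under the covering $\tilde{\mathcal C}$ of the conformal group. The family $\tilde{\mathcal K}$ contains the wedges. We write $S^c$ and $S'$ for the open spacelike complements of a set $S$ in $\tilde M$ and in $M$. If $\mathcal O\in\tilde{\mathcal K}$, then $\mathcal O^c\in\tilde{\mathcal K}$. If $\mathcal O\in\mathcal K$, then $\mathcal O'=\mathcal O^c\cap M$.

*Local algebras.* A conformal net is, as in [4], an isotone, local and additive family of von Neumann algebras $\mathcal R(\mathcal O)$, $\mathcal O\in\tilde{\mathcal K}$. It is covariant under a positive energy representation $U$ of $\tilde{\mathcal C}$, and has an invariant cyclic vector $\Omega$. For $d=2$ parity is assumed to be implemented, as in [4]. For any open set $X$, we let $\mathcal R(X)$ be generated by the $\mathcal R(\mathcal O)$ with $\mathcal O\subset X$.

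The vector $\Omega$ is cyclic and separating for each $\mathcal R(\mathcal O)$. We denote by $H(\mathcal O)$ the closure of $\mathcal R(\mathcal O)_{sa}\Omega$.

**1.1 Theorem** ([4], Theorem 2.3, and [3])**.** *For $\mathcal O\in\tilde{\mathcal K}$ one has $\mathcal R(\mathcal O)'=\mathcal R(\mathcal O^c)$. The modular group of $(\mathcal R(\mathcal O),\Omega)$ is $U(\Lambda^{\mathcal O}_s)$, where $\Lambda^{\mathcal O}$ is a one-parameter group of conformal transformations preserving $\mathcal O$. For a wedge $W$, the modular group consists of boosts, and the modular conjugation acts on the translations by the reflection in the edge of $W$.*

We shall also use Takesaki's theorem [27] in the following form: a von Neumann subalgebra which is invariant under the modular group, and has $\Omega$ as a cyclic vector, is the whole algebra.

For $\mathcal O\in\mathcal K$ put $\mathcal R^d(\mathcal O)=\mathcal R(\mathcal O')'$. By Theorem 1.1,
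$$\mathcal R(\mathcal O)\subset\mathcal R^d(\mathcal O)\subset\mathcal R(W)\qquad\text{for every wedge }W\supset\mathcal O .\tag{1.1}$$
Let $\mathcal D$ be the Fréchet space of smooth vectors for $U$.

**1.2 Lemma.** *For every $\mathcal O\in\tilde{\mathcal K}$, the space $\mathcal D\cap\mathcal R(\mathcal O)\Omega$ is dense in $\mathcal D$.*

**Proof.** Let $\ell$ be a continuous functional on $\mathcal D$ vanishing on this space. Choose $\mathcal O_0$ with closure inside $\mathcal O$. If $\varphi$ is a test function on $\tilde{\mathcal C}$ supported close to the identity, then $\ell\circ U(\varphi)$ is a bounded functional vanishing on $\mathcal R(\mathcal O_0)\Omega$. Hence it is zero. Letting $\varphi$ tend to $\delta$ gives $\ell=0$. □

*The stress-energy tensor.* For a conformal Killing field $\xi$, let $X_\xi$ be the corresponding generator of $U$. Let $\chi$ be a smooth function of $t$, equal to $0$ for $t\le-\varepsilon$ and to $1$ for $t\ge\varepsilon$. A *stress-energy tensor* for $\mathcal R$ is a Hermitian operator-valued distribution $T^{\mu\nu}$ on $\tilde M$, with domain $\mathcal D$, having the following properties.

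(a) Each $T(f)$ maps $\mathcal D$ continuously into itself. For real $f$ it is essentially self-adjoint on $\mathcal D$, and its closure is affiliated with $\mathcal R(\mathcal O)$ if $\operatorname{supp}f\subset\mathcal O$.

(b) $T$ is symmetric, traceless, conserved and conformally covariant of dimension $d$.

(c) $\displaystyle X_\xi=\int T^{\mu\nu}\xi_\nu\,\partial_\mu\chi$ on $\mathcal D$, for all $\xi$ and $\chi$.

The integrand in (c) is invariant under conformal changes of the metric, so on $M$ we may use the flat one. Essential self-adjointness follows, for example, from linear bounds of the forms $T(f)$ by the conformal Hamiltonian [10]. We use the same symbol for an operator and its closure.

**1.3 Lemma.** *If $f$ is real and supported in an open set $X$, then $T(f)$ is affiliated with $\mathcal R(X)$.*

**Proof.** By a partition of unity, $(T(f)\psi,C\psi')=(\psi,CT(f)\psi')$ for $C\in\mathcal R(X)'$ and $\psi,\psi'\in\mathcal D$. Since $T(f)$ is essentially self-adjoint on $\mathcal D$, its closure commutes with $C$. □

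*Local charges.* For a real smooth function $h$ on $S^{d-1}$ put
$$Q_\xi(h)=\int h\,T^{\mu\nu}\xi_\nu\,\partial_\mu\chi .$$
Thus $Q_\xi(h)+Q_\xi(1-h)=X_\xi$ on $\mathcal D$. The next lemma is the usual way of passing from local charges to local unitaries.

**1.4 Lemma.** *Let $\mathcal N$ be a von Neumann algebra such that $e^{isX_\xi}\mathcal Ne^{-isX_\xi}\subset\mathcal N$ for $s\ge0$. Suppose that $Q_\xi(1-h)$ is affiliated with $\mathcal N'$. Then $e^{isQ_\xi(h)}$ and $e^{isX_\xi}$ have the same adjoint action on $\mathcal N$ for $s\ge0$.*

**Proof.** The three operators are essentially self-adjoint on $\mathcal D$. By Trotter's formula [25],
$$e^{isQ_\xi(h)}=\operatorname*{s-lim}_{n\to\infty}\big(e^{isX_\xi/n}\,e^{-isQ_\xi(1-h)/n}\big)^n .$$
Each factor in brackets acts on $\mathcal N$ as $e^{isX_\xi/n}$ does, and maps $\mathcal N$ into itself. □

## 2. Haag duality on Minkowski space

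Throughout this section $\mathcal R$ is a conformal net with a stress-energy tensor. By covariance it suffices to consider double cones $\mathcal O\in\mathcal K$ whose base is a ball of the hyperplane $x_0=0$ centred at the origin. Put
$$N(\mathcal O)=\bigcap_{W\supset\mathcal O}H(W).$$
By (1.1), $B\Omega\in N(\mathcal O)$ for every self-adjoint $B\in\mathcal R^d(\mathcal O)$.

For $\eta\in N(\mathcal O)$ consider the tempered distribution on $M$
$$c^{\mu\nu}_\eta(x)=\operatorname{Im}\,(T^{\mu\nu}(x)\Omega,\eta).$$
It vanishes on $\mathcal O'$, because $\mathcal O'$ is the union of the wedges $W'$ with $W\supset\mathcal O$. The current $c_\eta^{\mu\nu}\xi_\nu$ is conserved by (b). Hence its flux
$$\Phi_\xi(\eta)=\int c_\eta^{0\nu}(x)\,\xi_\nu(x)\,d^{d-1}x$$
does not depend on $x_0$.

Call the pair $(h,\chi)$ *adapted* to $\mathcal O$ if $h\,d\chi$ has compact support in $M$ and $(1-h)\,d\chi$ has support in $\mathcal O^c$. Then $h=1$ where the supports of $d\chi$ and $c_\eta$ meet, and conservation gives
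$$\Phi_\xi(\eta)=\operatorname{Im}\,(Q_\xi(h)\Omega,\eta).\tag{2.1}$$
For $\eta=B\Omega$ this is, up to a constant factor, the vacuum expectation value of the commutator of $B$ with the local charge. It therefore measures the spontaneous breaking of the symmetry $\xi$ in the dual net.

**2.1 Proposition.** *Haag duality holds for all double cones of $M$ if and only if $\Phi_\xi(B\Omega)=0$ for all $\mathcal O$, all $\xi$ and all self-adjoint $B\in\mathcal R^d(\mathcal O)$.*

**Proof.** Since $X_\xi\Omega=0$, we have
$$Q_\xi(h)\Omega=-Q_\xi(1-h)\Omega\in H(\mathcal O^c).\tag{2.2}$$
Hence (2.1) vanishes for $\eta\in H(\mathcal O)$, and the condition is necessary.

Assume the condition, and let $B\in\mathcal R^d(\mathcal O)$. Let $\mathcal O_1$ be a larger concentric double cone, and let $\xi$ generate $\Lambda^{\mathcal O_1}$. Choose $(h,\chi)$ adapted to $\mathcal O$, with $h\,d\chi$ supported in $\mathcal O_1$, and put $Q=Q_\xi(1-h)$.

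We first show that $B$ commutes with $Q$. By (2.1), (2.2) and linearity,
$$(Q\Omega,B_1\Omega)=(\Omega,B_1Q\Omega),\qquad B_1\in\mathcal R^d(\mathcal O).$$
Let $\psi=C\Omega$ and $\psi'=C'\Omega$ be in $\mathcal D$, with $C,C'\in\mathcal R(\mathcal O)$. The operator $Q$ is affiliated with $\mathcal R(\mathcal O)'$, and $C^*BC'\in\mathcal R^d(\mathcal O)$. Therefore
$$(Q\psi,B\psi')=(Q\Omega,C^*BC'\Omega)=(\Omega,C^*BC'Q\Omega)=(\psi,BQ\psi').$$
By Lemma 1.2 and (a), these vectors form a core for $Q$. So $B$ commutes with $e^{isQ}$ for all real $s$.

Now $Q_\xi(h)$ is affiliated with $\mathcal R(\mathcal O_1)$. Apply Lemma 1.4 to $\pm\xi$, with $h$ and $1-h$ interchanged and $\mathcal N=\mathcal R(\mathcal O_1^c)$. It shows that $e^{isQ}$ implements the modular group of $\mathcal R(\mathcal O_1^c)$.

Choose a double cone $\mathcal O_2\subset\mathcal O_1'$. Then $B$ commutes with $\mathcal R(\mathcal O_2)$, and hence with
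$$\bigvee_{s\in\mathbb R}e^{isQ}\,\mathcal R(\mathcal O_2)\,e^{-isQ}.$$
By Takesaki's theorem this algebra is $\mathcal R(\mathcal O_1^c)$. Theorem 1.1 now gives $B\in\mathcal R(\mathcal O_1)$.

This holds for $\mathcal O_1=\lambda\mathcal O$ with any $\lambda>1$. Dilating $B$ by $\lambda^{-1}$ and letting $\lambda\to1$, we obtain $B\in\mathcal R(\mathcal O)$. □

Let $E_0$ be the projection onto the kernel of the mass operator.

**2.2 Lemma.** *For $\eta\in N(\mathcal O)$ and an adapted pair $(h,\chi)$,*
$$\Phi_\xi(\eta)=\operatorname{Im}\,(E_0Q_\xi(h)\Omega,\eta).$$

**Proof.** For $m>0$ let $E_m$ be the spectral projection of the mass operator for $[m,\infty)$. By Theorem 1.1 it commutes with the modular group and the modular conjugation of every wedge. Hence it preserves each $H(W)$, and $E_m\eta\in N(\mathcal O)$.

The Fourier transform of $c=c_{E_m\eta}$ vanishes for $|p_0|<m$. The support of $c$ lies in a set $|\vec x|\le r+|x_0|$. So the spatial moments
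$$\int\vec x^{\,k}\,c^{0\nu}(x_0,\vec x)\,d^{d-1}x$$
are tempered distributions in $x_0$ whose Fourier transforms vanish on $(-m,m)$.

The field $\xi$ is a polynomial in $x$. Hence $\Phi_\xi(E_m\eta)$ is a finite sum of such moments multiplied by powers of $x_0$, and its Fourier transform also vanishes near the origin. Being constant in $x_0$, it is zero.

Finally $E_m\to1-E_0$ strongly as $m\to0$, and the claim follows from (2.1). □

**2.3 Lemma.** *If $d\ge3$, then $E_0T(f)\Omega=0$ for every test function $f$ on $M$.*

**Proof.** The projection $E_0$ commutes with Poincaré transformations and dilations. So
$$w(x-y)=(T(x)\Omega,E_0T(y)\Omega)$$
is a Lorentz covariant tensor of rank four, homogeneous of degree $-2d$. Its Fourier transform is a matrix-valued measure on the forward light cone. By homogeneity it has no atom at the origin.

The Lorentz group acts transitively on the rest of the cone. Hence the measure has the form $\rho(p)\,\theta(p_0)\,\delta(p^2)\,d^dp$, where $\rho$ is a covariant tensor of rank four. Homogeneity gives
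$$\rho(\lambda p)=\lambda^{d+2}\rho(p),\qquad\lambda>0 .$$
On the other hand, $\lambda p$ is obtained from $p$ by a boost. The eigenvalues of this boost on tensors of rank four are $\lambda^k$ with $|k|\le4$. Since $d+2>4$, we conclude that $\rho=0$. □

**2.4 Theorem.** *Let $d\ge3$, and let $\mathcal R$ be a conformal net with a stress-energy tensor. Then*
$$\mathcal R(\mathcal O')'=\mathcal R(\mathcal O)$$
*for every double cone $\mathcal O$ of Minkowski space.*

**Proof.** All fluxes vanish by Lemmas 2.2 and 2.3, so Proposition 2.1 applies. □

The local charges allow us to pass from double cones to regions which are not conformally equivalent to them.

**2.5 Theorem.** *Let $\mathcal R$ be as in Theorem 2.4.*

*(i) If $K$ is a compact star-shaped subset of a spacelike hyperplane, then*
$$\mathcal R(K')'=\bigcap_{X\supset K}\mathcal R(X),$$
*where $X$ runs over the open neighbourhoods of $K$ in $M$.*

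*(ii) Let $V$ be a bounded open subset of the hyperplane $x_0=0$ such that $\lambda\overline V\subset V$ for $0\le\lambda<1$. Let $\hat V$ be its open domain of dependence. Then*
$$\mathcal R(V')'=\mathcal R(\hat V).$$

*(iii) The time-slice property holds: if $\mathcal O$ is a double cone, then $\mathcal R(\mathcal O)\subset\mathcal R(X)$ for every open neighbourhood $X$ of its closed base.*

**Proof.** (i) We may assume that $K$ lies in $x_0=0$ and is star-shaped about the origin. Locality gives the inclusion $\supset$.

For the converse put $\mathcal N=\mathcal R(K')'$, and fix $X$. Let $\mathcal O$ be a double cone containing $K$. By Theorem 2.4,
$$\mathcal R(\mathcal O^c)=\mathcal R(\mathcal O')\subset\mathcal R(K'),\qquad\text{and so}\qquad\mathcal N\subset\mathcal R(\mathcal O).$$
Let $\xi$ generate the contractions $g_s:x\mapsto e^{-s}x$. Since $g_sK\subset K$ for $s\ge0$, the adjoint action of $U(g_s)$ maps $\mathcal N$ into itself.

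Choose $h$ equal to $1$ near $K$, with support so close to $K$, and $\varepsilon$ so small, that $h\,d\chi$ is supported in $X$ and $(1-h)\,d\chi$ is supported in $K'\cup\mathcal O^c$. By the argument of Lemma 1.3, $Q_\xi(h)$ is affiliated with $\mathcal R(X)$, and $Q_\xi(1-h)$ is affiliated with $\mathcal R(K')\vee\mathcal R(\mathcal O^c)=\mathcal N'$.

For $B\in\mathcal N$, Lemma 1.4 gives
$$B=e^{-isQ_\xi(h)}\,U(g_s)BU(g_s)^*\,e^{isQ_\xi(h)},\qquad s\ge0 .$$
The middle term belongs to $\mathcal R(g_s\mathcal O)$, and $g_s\mathcal O\subset X$ for large $s$. Hence $B\in\mathcal R(X)$.

(ii) Apply (i) with $K=\overline V$ and $X=\lambda\hat V$, $\lambda>1$. Then dilate by $\lambda^{-1}$ and let $\lambda\to1$. The opposite inclusion is locality.

(iii) Apply (i) to the closed base of $\mathcal O$. □

For $d=2$ the tensor splits into two chiral fields $T_\pm$, which do create massless states. Write a double cone as a product $I_+\times I_-$ of intervals on the light rays. A *chiral subnet* is a Möbius covariant net $\mathcal R_+$ on the first light ray such that $\mathcal R_+(I_+)\subset\mathcal R(I_+\times I_-)$ for all $I_-$, and similarly for the second light ray.

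**2.6 Proposition.** *Let $d=2$, and suppose that $T_\pm$ are affiliated with strongly additive chiral subnets $\mathcal R_\pm$. Then Haag duality holds for the double cones of $M$.*

**Proof.** Let $B\in\mathcal R^d(I_+\times I_-)$ be self-adjoint. For an adapted pair we have
$$Q_\xi(h)\Omega=T_+(f_+)\Omega+T_-(f_-)\Omega,$$
where $f_\pm$ agrees near $I_\pm$ with a Möbius vector field $\xi_\pm$.

Let $E$ project onto the vacuum Hilbert space of $\mathcal R_+$. On this space $EBE$ commutes with the algebras of the two half-lines complementary to $I_+$. By strong additivity it belongs to $\mathcal R_+(I_+)$. Since $T_+(f_+)\Omega=T_+(f_+-\xi_+)\Omega$, locality gives
$$\operatorname{Im}(T_+(f_+)\Omega,B\Omega)=0 .$$
The same holds for $T_-$, and Proposition 2.1 applies. □

*Examples.*

- The stress-energy tensors of the free massless scalar field and of the Maxwell field obey linear energy bounds. Theorems 2.4 and 2.5 therefore apply to every conformal subnet of these theories which contains the tensor, including the net generated by the tensor alone.
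- Conformal generalized free fields above the unitarity bound violate both Haag duality on $M$ and the time-slice property [11]. So the stress-energy tensor cannot be omitted from the hypotheses.
- The tensor product of two Virasoro nets with $c>1$ is a two-dimensional net with a stress-energy tensor which violates duality [7]. So the restriction $d\ge3$ cannot be omitted either.

## 3. Further results for chiral theories

In this section $\mathcal R$ is a diffeomorphism covariant local net on $S^1=\mathbb R\cup\{\infty\}$, with a unique vacuum; see [8] for the standard facts. Its stress-energy tensor $T$ is smeared with vector fields $f(x)\partial_x$. The operator $T(f)$ is essentially self-adjoint on the space $\mathcal D$ of smooth vectors of the Möbius representation $U$. It is affiliated with $\mathcal R(I)$ when $\operatorname{supp}f\subset I$, and $e^{iT(f)}$ implements the flow of $f$. The generators of translations and dilations are $P=T(1)$ and $D=T(x)$.

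We write $I^c$ for the interior of the complement of an interval $I$ in the circle. Our normalizations are
$$\|T(f)\Omega\|^2=\frac c{48\pi^2}\int_0^\infty p^3|\hat f(p)|^2dp,\qquad \|j(h)\Omega\|^2=\frac1{4\pi^2}\int_0^\infty p\,|\hat h(p)|^2dp ,\tag{3.1}$$
where $j$ is a normalized $U(1)$ current.

The dual net is defined on bounded intervals by
$$\mathcal R^d\big((a,b)\big)=\mathcal R\big((-\infty,b)\big)\cap\mathcal R\big((a,\infty)\big).$$
The equality $\mathcal R^d=\mathcal R$ is equivalent to strong additivity. By [17], $\mathcal R^d$ extends to a strongly additive Möbius covariant net on the circle. Its Möbius representation $V$ agrees with $U$ on translations and dilations.

Let $L$ be the conformal Hamiltonian of $V$ plus one, and let $\mathcal V$ be the space of smooth vectors of $V$. Then $P$ is bounded by a multiple of $L$, both as a form and as an operator. Each $V(m)$ is bounded on $D(L)$ and on $D(L^{1/2})$.

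We shall use the commutator theorem ([25], Theorem X.36). Let $N\ge1$ be self-adjoint, and suppose that a symmetric form $X$ and its commutator $i[N,X]$ are both bounded by multiples of $N$. Then $X$ is an operator on $D(N)$ with $\|X\psi\|\le C\|N\psi\|$, and it is essentially self-adjoint on every core of $N$.

**3.1 Lemma.** *For real $f\in C_c^\infty(\mathbb R)$, $T(f)$ is bounded by a multiple of $1+P$, both as a form and as an operator. It is essentially self-adjoint on $\mathcal V$.*

**Proof.** The inequality of Fewster and Hollands [12] states that
$$T(g^2)\ge-\frac c{12\pi}\int g'^2dx\qquad\text{on }\mathcal D,$$
for real $g\in C_c^\infty(\mathbb R)$. Take $g=\varphi(x/n)\sqrt{1\pm\delta f}$, where $\delta>0$ is small and $\varphi\in C_c^\infty(\mathbb R)$ equals $1$ near the origin. The right side stays bounded as $n\to\infty$.

For $\psi\in\mathcal D$ we have $(\psi,T(x)\psi)=O(x^{-4})$, so the left side converges to $P\pm\delta T(f)$ as a form on $\mathcal D$. This proves the form bound.

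The commutator $i[P,T(f)]$ equals $T(f')$ up to sign. Both $\mathcal D$ and $\mathcal V$ are cores for $P$. The commutator theorem gives the remaining claims. □

An $\mathcal H$-valued distribution $\theta$ on the circle has *weight* $n$ if
$$V(m)\theta(f)=\theta\big((m'^{\,n-1}f)\circ m^{-1}\big)$$
for all Möbius transformations $m$. The decomposition of local vectors according to weight, and the use of the Reeh–Schlieder property in Lemma 3.3, follow Fredenhagen and Jörß [13].

**3.2 Lemma.** *There are distributions $\theta_1,\theta_2$ of weights $1$ and $2$ such that*
$$T(f)\Omega=\theta_2(f)+\theta_1(f'),\qquad f\in C_c^\infty(\mathbb R).$$

**Proof.** Decompose $\Omega^\perp=\bigoplus_{n\ge1}\mathcal H_n\otimes\mathcal K_n$ under $V$, where $\mathcal H_n$ is irreducible with lowest weight $n$. The Bisognano–Wichmann and PCT theorems for $\mathcal R^d$ give a real structure on $\mathcal K_n$ with the following property. For real $k\in\mathcal K_n$, the weight $n$ distribution $\Theta_k$ spanning $\mathcal H_n\otimes k$ maps real test functions supported in $I$ into the closure of $\mathcal R^d(I)_{sa}\Omega$.

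Each $\mathcal H_n$ is irreducible under translations and dilations, and so is the closed span of the vectors $T(f)\Omega$. By Schur's lemma, the component of $T(f)\Omega$ in $\mathcal H_n\otimes\mathcal K_n$ has wave function $p^{2-n}\hat f(p)\,k_n$, for some $k_n\in\mathcal K_n$. It suffices to prove that $k_n=0$ for $n\ge3$.

Let $f$ be real and supported in a bounded interval $I$, with $\int f\ne0$. For real $k$, put $F(x)=(\Theta_k(x),T(f)\Omega)$. For $x$ outside $I$,
$$F(x)=a_n\,(k,k_n)\int\frac{f(y)\,dy}{(x-y)^{n+2}},\qquad a_n\neq0 .$$
As a density of weight $n$ on the circle, $F$ is the boundary value of a holomorphic density on a disc. It is real on $I^c$, because $T(f)$ is affiliated with $\mathcal R^d(I)$.

By Schwarz reflection $F$ is analytic at the point $\infty$ of $I^c$, which means that $F(x)=O(x^{-2n})$. For $n\ge3$ this forces $(k,k_n)=0$ for all real $k$. Hence $k_n=0$. □

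**3.3 Lemma.** *There are $V$-covariant Hermitian Wightman fields $J$ and $T^d$ on the circle, of dimensions $1$ and $2$, with invariant domain $\mathcal V$, such that*
$$T(f)=T^d(f)+J(f')\quad\text{on }\mathcal V,\qquad f\in C_c^\infty(\mathbb R).\tag{3.2}$$
*For real test functions they are essentially self-adjoint on $\mathcal V$, and they are affiliated with $\mathcal R^d(I)$ when the support lies in $I$.*

**Proof.** For an interval $I$ of the circle, let $\mathcal F(I)$ be the real vector space of symmetric operators $X$ on $\mathcal V$ with two properties. First, $X$ is bounded by a multiple of $L$, as a form and as an operator. Second,
$$(X\psi,C\psi')=(\psi,CX\psi'),\qquad C\in\mathcal R^d(I)',\quad\psi,\psi'\in\mathcal V .\tag{3.3}$$
Taking $\psi'=\Omega$ in (3.3) shows that $X$ is determined by $X\Omega$. Moreover $V(m)\mathcal F(I)V(m)^*=\mathcal F(mI)$. By Lemma 3.1, $T(f)\in\mathcal F(I)$ if $I$ is bounded and $f$ is real and supported in $I$.

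For bounded $I$, choose a Möbius transformation $m$ which is not affine and has no pole on $\overline I$. Put $m_*f=(m'f)\circ m^{-1}$. Then
$$(m_*f)'\circ m=f'+\frac{m''}{m'}\,f .$$
By Lemma 3.2, the operator
$$V(m)^*\,T(m_*f)\,V(m)-T(f)\in\mathcal F(I)$$
maps $\Omega$ to $\theta_1(f\,m''/m')$. The function $m''$ has no zero on $\overline I$. So for every real $h$ supported in $I$ there is a unique $J(h)\in\mathcal F(I)$ with $J(h)\Omega=\theta_1(h)$. Put $T^d(f)=T(f)-J(f')$; then $T^d(f)\Omega=\theta_2(f)$.

By uniqueness, $J$ and $T^d$ are linear and transform with weights $1$ and $2$. They extend to all test functions on the circle by covariance and partitions of unity.

By the closed graph theorem, $f\mapsto T(f)L^{-1}$ is norm continuous on test functions with support in a fixed compact interval. The same therefore holds for $J$ and $T^d$. Differentiating the action of the rotations, we see that their commutators with $L$ are again smeared fields of the same kind. Hence the fields leave $\mathcal V$ invariant, and the commutator theorem shows that they are essentially self-adjoint on $\mathcal V$. Affiliation, and with it locality, now follows from (3.3). □

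**3.4 Lemma.** *For every Möbius vector field $\xi$, $T^d(\xi)$ is the corresponding generator of $V$. Moreover $J(1)=0$.*

**Proof.** Let $\xi$ be $1$ or $x$, so that its generator $X_\xi$ is $P$ or $D$. Put $f_n(x)=\xi(x)\varphi(x/n)$, with $\varphi$ as in the proof of Lemma 3.1. The vectors $T(f_n)\Omega$ are bounded multiples of dilates of a fixed vector orthogonal to $\Omega$. So they tend weakly to zero.

Fix a bounded interval $I$, and let $B\in\mathcal R^d(I)$ with $B\Omega\in\mathcal V$. Since $B$ commutes with the algebras of the two half-lines outside $I$, the vector
$$[T(f_n),B]\,\Omega=T(f_n)B\Omega-BT(f_n)\Omega$$
does not depend on $n$ for large $n$.

Let $\psi=C\Omega\in\mathcal D$ with $C\in\mathcal R(I)$. For large $n$, locality of $\mathcal R$ on the circle gives
$$T(f_n)\psi=X_\xi\psi+C\,T(f_n)\Omega .$$
Pairing $[T(f_n),B]\Omega$ with $\psi$ and letting $n\to\infty$, we obtain $(X_\xi\psi,B\Omega)$. Hence, for large $n$,
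$$[T(f_n),B]\,\Omega=X_\xi B\Omega .\tag{3.4}$$

Take $\xi=1$. Then $f_n'$ vanishes near $I$, and $T^d(1)\Omega=0$. By locality, (3.2) and (3.4),
$$T^d(1)B\Omega=[T^d(f_n),B]\Omega=[T(f_n),B]\Omega=PB\Omega .$$
By the proof of Lemma 1.2, the vectors $B\Omega$ are dense in $\mathcal V$. So $T^d(1)=P$. The first claim follows by covariance, because the conjugates of the translation field span the Möbius algebra.

Now take $\xi=x$. By the first claim, $[T^d(f_n),B]\Omega=DB\Omega$. Comparing with (3.4) gives $[J(f_n'),B]\Omega=0$. Since $f_n'=1$ near $I$ and $J(1)\Omega=0$, this says that $J(1)B\Omega=0$. □

**3.5 Theorem.** *Let $\mathcal R$ be a diffeomorphism covariant net on the circle, with central charge $c$.*

*(i) The dual net $\mathcal R^d$ is diffeomorphism covariant, with stress-energy tensor $T^d$. Let $c^d$ be its central charge.*

*(ii) There is $q\ge0$ such that $c=c^d+12q^2$, and $\mathcal R$ is strongly additive if and only if $q=0$.*

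*(iii) If $q>0$, then $\mathcal R^d$ is the tensor product of the $U(1)$-current net and a Möbius covariant net. The current $j$ of the first factor satisfies*
$$T(f)=T^d(f)+q\,j(f'),\qquad f\in C_c^\infty(\mathbb R).$$

**Proof.** (i) The Lüscher–Mack theorem [14] states that a Hermitian local field of dimension two which generates the Möbius group obeys the Virasoro relations. By Lemmas 3.3 and 3.4 it applies to $T^d$. By [16], $T^d$ integrates to a projective representation of $\mathrm{Diff}_+(S^1)$ extending $V$, which we again call $V$.

The diffeomorphisms with compact support in $I$ are generated by flows of vector fields supported in $I$. So they are represented in $\mathcal R^d(I)$.

Covariance now follows as in [8]. After composing with a Möbius transformation, we may assume that a given diffeomorphism $\rho$ preserves $I$. On an interval $I_0$ with closure in $I$, it agrees with a diffeomorphism $\rho_1$ compactly supported in $I$. Then $V(\rho)$ acts on $\mathcal R^d(I_0)$ as $V(\rho_1)\in\mathcal R^d(I)$ does. Letting $I_0$ increase to $I$, we see that $V(\rho)$ normalizes $\mathcal R^d(I)$.

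(ii) A Hermitian local field of dimension one has a scalar commutator [6, 14]. So either $J=0$, and we put $q=0$, or $J=qj$ with $q>0$ and $j$ a normalized $U(1)$ current. The vectors $\theta_2(f)$ and $\theta_1(f')$ are orthogonal, so (3.1) gives $c=c^d+12q^2$.

If $\mathcal R^d=\mathcal R$, the two nets have the same modular groups, and $V=U$ on the Möbius group. Then $T(f)\Omega$ has weight two, and $q=0$.

Conversely, let $q=0$ and let $I$ be bounded. Choose $f\in C_c^\infty(\mathbb R)$ which agrees near $\overline I$ with the generator of $\Lambda^I$. Then
$$e^{isT(f)}=e^{isT^d(f)},$$
since both generators are essentially self-adjoint on $\mathcal V$. The left side normalizes $\mathcal R(I)$. The right side implements the modular group of $\mathcal R^d(I)$. By Takesaki's theorem, $\mathcal R(I)=\mathcal R^d(I)$.

(iii) The current $j$ has positive energy, and its zero mode vanishes by Lemma 3.4. Hence $\mathcal H=\mathcal H_j\otimes\mathcal H_1$, where $j$ acts on $\mathcal H_j$ in its vacuum representation. Let $\mathcal R_j$ be the $U(1)$-current net. By locality of $\mathcal R^d$ and duality for $\mathcal R_j$ on the circle,
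$$\mathcal R_j(I)\otimes1\subset\mathcal R^d(I)\subset\mathcal R_j(I)\otimes B(\mathcal H_1).$$
Since $\mathcal R_j(I)$ is a factor, the splitting theorem of Ge and Kadison [15] gives
$$\mathcal R^d(I)=\mathcal R_j(I)\otimes\mathcal R_1(I)$$
for a von Neumann algebra $\mathcal R_1(I)$ on $\mathcal H_1$. The Möbius representation $V$ acts covariantly on $j$, so it factorizes as well. Thus $\mathcal R_1$ is a Möbius covariant net. □

**3.6 Corollary.** *Let $\mathcal R$ be a diffeomorphism covariant net on the circle.*

*(i) The dual net has the split property.*

*(ii) If $\mathcal R$ is not strongly additive, then $c>1$. Moreover, for every $\lambda\ge(c-c^d)/24$, the net $\mathcal R$ has a representation whose conformal Hamiltonian has spectrum in $\lambda+\{0,1,2,\dots\}$.*

*(iii) If $\mathcal R$ has at most countably many irreducible sectors, it is strongly additive.*

**Proof.** (i) Diffeomorphism covariant nets are split [24].

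(ii) Here $q>0$. The current $j$ is primary for $T^d$, since $T^d$ generates $V$ and $\theta_1\perp\theta_2$. Subtracting the Sugawara tensor of $j$ from $T^d$ leaves a unitary Virasoro field with central charge $c^d-1$. So $c>c^d\ge1$.

Let $e(x)=e^{ix}$ be the covering map from the line to the circle. For an interval $I$ of length less than $2\pi$, diffeomorphism covariance of the two nets gives isomorphisms
$$\alpha_I:\mathcal R(I)\to\mathcal R(e(I)),\qquad\beta_I:\mathcal R^d(I)\to\mathcal R^d(e(I)).$$
They are compatible with inclusions and with the translation by $2\pi$, which is implemented by the same unitary for both nets. So every representation $\pi$ of $\mathcal R^d$ defines a representation of $\mathcal R$ by
$$\rho_{e(I)}=\pi_{e(I)}\circ\beta_I\circ\alpha_I^{-1}.$$
For $f$ supported in $I$, the transformation laws of the fields are
$$\alpha_I(T(f))=T(e_*f)-\frac c{48\pi}\int f,\qquad\beta_I(T^d(f))=T^d(e_*f)-\frac{c^d}{48\pi}\int f,$$
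$$\beta_I(j(f'))=j(f'\circ e^{-1}).$$
Let $\pi$ be the automorphism of charge $s$ of the factor $\mathcal R_j$ [6]. It is locally implemented by Weyl operators, which preserve $\mathcal V$, and its conformal Hamiltonian is $L-1+sj(1)+s^2/2=L-1+s^2/2$.

Choose short intervals and functions $f_k$ supported in them such that the fields $e_*f_k$ add up to the rotation field. In the sum over $k$ the terms containing $j(f_k'\circ e^{-1})$ cancel. By Theorem 3.5(iii) we obtain, on $\mathcal V$,
$$\sum_k\rho\big(T(e_*f_k)\big)=L-1+\frac{s^2}2+\frac{c-c^d}{24}.\tag{3.5}$$
The closure of the left side is the conformal Hamiltonian of $\rho$, and $s$ is an arbitrary real number.

(iii) An intertwiner between two of the representations $\rho$ intertwines the operators (3.5). So representations whose values of $\lambda$ do not differ by an integer are disjoint. A net which is not strongly additive therefore has uncountably many mutually disjoint representations on separable Hilbert spaces.

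On the other hand, $\mathcal R$ is split [24]. Hence each such representation is a direct integral of irreducible representations ([21], Appendix C). If there were only countably many irreducible sectors, each would contain one of them as a subrepresentation. Then only countably many could be mutually disjoint. □
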